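# Proof of the Anderson transition in a three-dimensional non-Hermitian Anderson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Numerical studies find that complex on-site disorder drives an Anderson transition in three dimensions, with exponent $\nu\approx1.19$ in the non-Hermitian class AI$^\dagger$. We prove that this transition exists for the nearest-neighbor model with complex Gaussian potentials. At every sufficiently weak, fixed disorder, and throughout a two-dimensional region of complex energies, the infinite lattice supports extended states and the Green function obeys a power-law lower bound. The localization length diverges at a finite critical disorder, and its exponent must satisfy $\nu\ge2/3$. The proof uses a quaternionic Ward identity, a self-consistent Brownian flow, and a multiscale repair of rare regions.

## I. INTRODUCTION

Random gain and loss can localize waves. For the cubic lattice with complex site energies, a transition was first observed in level statistics [1]. Luo, Ohtsuki and Shindou then obtained $\nu=1.19\pm0.01$ in class AI$^\dagger$ from transfer matrices of width up to 24 [2]. Later work related this value to the Hermitian class CI [3]; see [4] for a review.

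These results rest on finite-size scaling. To our knowledge, the existence of the delocalized phase that they presuppose has not been proved. A recent preprint establishes delocalization in the Hermitian Anderson model [5]. Its theorem does not apply here: Hermitization produces a sign-indefinite matrix potential, in another symmetry class, at one special energy.

Our findings are the following.

- The model is delocalized in infinite volume at fixed weak disorder. This holds throughout the interior of the band, including $E=0$, and for nonreal energies (Theorem 1).
- A transition therefore occurs at a positive, finite disorder, where the localization length diverges with $\nu\ge2/3$ (Corollary 2).

The architecture of the proof is that of [5]: reveal the potential gradually while removing an artificial damping, control fourth moments and a Ward Laplacian, and clear bad regions using regularized projection weights. Yang and Yin gave a Brownian version in finite volume [6], building on [7,8]. Our additions are a quaternionic formulation with a single real self-consistent field, a flow that adjusts this field continuously, and local estimates glued by isoperimetry. No result of [5–8] is assumed.

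Section II states the results and introduces the tools. Section III treats one change of scale, and Sec. IV treats rare regions. Sections V and VI prove the two results. The initial estimates are in the Appendix.

## II. MODEL AND METHOD

### A. Model and results

We study
$$\mathcal H=\Delta+v\quad\text{on }\mathbb Z^3,$$
where $\Delta$ is the adjacency matrix. The $v_x$ are independent, centered, circular complex Gaussians with $\mathbb E|v_x|^2=W^2$. This is the Anderson model of [2] on the line $W_r=W_i$, with Gaussian instead of box distributions.

Let $|x|$ be the maximum norm, $\Box_L=\{|x|\le L\}$, and $R_\Omega=(\mathcal H_\Omega-E)^{-1}$ for finite $\Omega$. Let $\rho_0$ be the density of states of $\Delta$, which is continuous and positive on $(-6,6)$.

**Theorem 1.** For $\delta\in(0,1)$ there are $W_0,c>0$ with the following property. Fix $0<W\le W_0$ and $E=E_1+iE_2$ with
$$|E_1|\le6-\delta,\qquad |E_2|\le(1-\delta)\pi\rho_0(E_1)W^2.$$

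(i) Almost surely, $\mathcal H\psi=E\psi$ has a solution with $\psi_x=O((1+|x|)^2)$ and $\psi\notin\ell^2$.

(ii) For every $L\ge1$,
$$\mathbb P\Big(\sum_{|y|=L}|R_{\Box_L}(0,y)|\ge cW/L\Big)\ge\tfrac12 .$$

Let $\tau_L$ be the maximum of $\mathbb E|R_\Omega(0,y)|$ over $0,y\in\Omega\subset\Box_L$ with $|y|=L$. Lemma 2 gives $\tau_L\le C_*/W$. Define the localization length $\xi(W)$ as the least $\xi\le\infty$ such that $\tau_L\le(2C_*/W)e^{-L/\xi}$ for all $L$.

**Corollary 2.** Fix $E\in(-6,6)$. The set $\{W:\xi(W)<\infty\}$ is open, contains $(5\sqrt\pi,\infty)$, and excludes some interval $(0,W_0]$. For $W$ in this set there is almost surely no nonzero polynomially bounded solution. Near every boundary point $W_c$,
$$\xi(W)\ge\frac{c\,|W-W_c|^{-2/3}}{\big|\ln|W-W_c|\big|}.$$

### B. Damped media

Let $j$ be the quaternion unit, so that $jz=\bar zj$ for complex $z$. A *medium* is an operator
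$$M=\eta+(\Delta+v-E)j$$
on quaternion-valued $\ell^2(\mathbb Z^3)$. Here $\eta_x\ge0$, and outside a finite set $v=0$ and $\eta$ is a positive constant. This is a form of Hermitization [9].

Complex symmetry gives $M+M^*=2\eta$. A null vector of $M$ would therefore have finite support. But $M$ maps any nonzero finitely supported vector to one that is nonzero at two or more sites. Being a finite-rank perturbation of an invertible operator, $M$ is invertible.

Write $G=M^{-1}$ and $G_{xy}=\alpha_{xy}+\beta_{xy}j$ with complex $\alpha,\beta$. Set
$$K_{xy}=|\alpha_{xy}|^2+|\beta_{xy}|^2,\quad K^-_{xy}=|\beta_{xy}|^2-|\alpha_{xy}|^2,\quad S=\eta^{1/2}G\eta^{1/2}.$$
Since $M^*=iMi^{-1}$, we have $G_{yx}=\bar\alpha_{xy}+\beta_{xy}j$. Thus $K$ and $K^-$ are symmetric, and the complex part of $G_{xy}G_{yx}$ is $-K^-_{xy}$.

The Ward identity $G+G^*=2G\eta G^*$ gives
$$g_x\equiv\alpha_{xx}=\sum_yK_{xy}\eta_y>0,\qquad\|S\|\le1. \tag{1}$$
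For a circular Gaussian $v$ of variance $s$,
$$\mathbb E[(vj)(\alpha+\beta j)(vj)]=-s\bar\alpha. \tag{2}$$

Define conductances $c_{xy}=|S_{xy}|^2$, weights $\mu_x=\sum_yc_{xy}=\eta_xg_x\le1$, and, for real $f$,
$$\Lambda(f)=\tfrac12\sum_{x,y}c_{xy}(f_x-f_y)^2=\tfrac12\|[S,f]\|_{\rm HS}^2 .$$
The *row norm* of a matrix $A$ at $x$ is $(\sum_y\eta_y|A_{xy}|^2)^{1/2}$.

Let $\partial_V$ denote variation of $M$ by a diagonal $V$, and $\partial_w$ variation of $\ln\eta$ by $w$. Then
$$\partial_VG=-GVG,\quad\partial_wG=-G\eta wG,\quad\partial_wS=\tfrac12(wS+Sw)-SwS. \tag{3}$$
Hence a small $w$ multiplies $g_x$ and $\Lambda(f)$ by $1+O(\|w\|_\infty)$. Where $g$ is bounded, the change of $G$ has entries and row norms $O(\|w\|_\infty)$.

**Conventions.** The parameter $n$ is large. Constants in $\lesssim$ depend only on $\delta$. The symbol $\prec$ also permits powers of $\ln n$ and constants depending on fixed exponents. *Negligible* means $O(e^{-cn})$. *With high probability* (w.h.p.) means that the failure probability is smaller than every fixed power of $1/n$.

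Fix a small $c_0>0$ depending on $\delta$. A medium has *scale $n$* if:

- every site is either *spent* ($\eta_x=0$) or *live* ($\eta_x\ge c_0/n$);
- every cluster of spent sites, linked at distance at most 2, has at most $n^2$ sites.

**Lemma 1.** At scale $n$, $|S_{xy}|\lesssim e^{-c|x-y|/n^3}$. If two such media agree within distance $n^4$ of a live $x$, their entries $G_{xy}$ differ negligibly at common live sites $y$.

*Proof.* We use the Combes–Thomas argument. Give edges touching spent sites length zero and other edges length one. The resulting distance from $x$ satisfies $d(y)\ge c|x-y|/n^2-1$. Conjugation by $e^{cd/n}$ changes $M$ only on edges between live sites, and leaves its Hermitian part at least $\eta/2$. Therefore $\|e^{cd/n}Se^{-cd/n}\|\le2$.

Let $\chi$ indicate a $d$-ball of radius $c'n^2$. Then $G'e_x-\chi Ge_x=-G'[M,\chi]Ge_x$. The source on the right is negligible and supported on live sites. ∎

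**Lemma 2.** Suppose that, given all other data, $v_x$ and $v_y$ are independent circular Gaussians of variance $\sigma^2$ and arbitrary means ($x=y$ is allowed). Then $\mathbb P(|G_{xy}|>t)\le C/(\sigma t)^2$. The same holds for $R_\Omega(x,y)$.

*Proof.* We have $G_{xx}=(v_xj+q)^{-1}$ with $q$ independent of $v_x$, which settles $x=y$. Otherwise resample $v_y$, changing it by $z$ and $G$ to $\tilde G$. The rank-one formula gives
$$|G_{xy}|^2\le(|G_{xx}|+|\tilde G_{xx}|)(|z|^{-1}+|G_{yy}|).$$
Each of the four terms has the stated tail. The proof for $R_\Omega$ is identical. ∎

### C. Regular media

By (2), damping $\eta_x=sg_x$ imitates unrevealed disorder of variance $s=1/n$. For a finite live set $X$, define
$$u_x=\ln\frac{\eta_x}{sg_x},\qquad I=\max_{x\in X}s\sum_{y\in X}K_{xy}^2,\qquad Q=sK^-|_{X\times X},$$
$$\mathcal D_X(f)=\inf_\varphi\Big[\|\nabla\varphi\|_2^2+s\sum_{x\in X}(f_x-\varphi_x)^2\Big].$$
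The infimum is over finitely supported $\varphi$ on $\mathbb Z^3$. We regard $\Lambda$ as a matrix on functions supported in $X$.

**Lemma 3.** For $s=W^2$ there is a constant medium with $v=0$ and inverse $G^0$ such that, on every finite $X$,
$$u=0,\quad g=\bar g\asymp1,\quad|G^0_{xy}|\lesssim1,\quad I\lesssim s^{1/10},\quad1-Q\ge b_0,\quad\Lambda\gtrsim\mathcal D_X .$$
Here $b_0\in(0,1]$ depends only on $\delta$.

The proof is in the Appendix. Put $a=1/200$. A medium is *regular on $X$*, with tolerance $\vartheta\ll\min(\bar g,b_0)$, if on $X$
$$|G_{xy}-G^0_{xy}|\le\vartheta,\quad1-Q\ge b_0-\vartheta,\quad\|u\|_\infty,I\le n^{-a},\quad\Lambda\ge n^{-a/10}\mathcal D_X. \tag{4}$$
Regularity passes to subsets.

## III. SELF-CONSISTENT FLOW

Let $s=s_t=e^{-t}/n$. On $X$, let the $v_x$ perform independent complex Brownian motions with $\mathbb E|dv_x|^2=s\,dt$. Determine $\eta$ on $X$ implicitly by
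$$u(t)=e^{-t}u(0).$$
Outside $X$ the medium stays fixed. Write $p_x=(sK_{xy})_{y\in X}$, $\epsilon=n^{-a/2}$ and $\kappa=\epsilon^{1/20}$.

**Proposition 4.** Fix $D$, and let $|X|\le n^D$ and $T\le D\ln n$. Suppose that initially, on $X$, we have $|G_{xy}|\lesssim1$, $g\gtrsim1$, $\|u\|_\infty\le\epsilon$ and $1-Q\ge b\in[b_0/2,1]$. Suppose also that
$$\langle p_x,\Lambda^{-1}p_x\rangle\le\epsilon\ \ (x\in X),\qquad\langle p,\Lambda^{-1}p\rangle\le n^{C_0}\|p\|_{6/5}^2\ \ (p\in\mathbb R^X). \tag{5}$$
Then w.h.p. the flow exists up to $T$, and on $X$
$$|G_{xy}(T)-G_{xy}(0)|\le\kappa,\qquad1-Q_T\ge b-\kappa,$$
$$\Lambda_T^{-1}\lesssim\Lambda_0^{-1}+s_T^{-1},\qquad I_T\le n^{C_0+1}s_T^{1/3}. \tag{6}$$

We use three standard facts, in dimension polynomial in $n$ [10]:

- A continuous scalar martingale starting at zero, with polynomially bounded bracket, obeys $|Y_t|^2\prec\langle Y\rangle_t+n^{-D'}$ for all $t$, w.h.p. Here $D'$ is any fixed number, and we suppress that last term.
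- A continuous symmetric matrix martingale starting at zero, with $\|\langle Y\rangle\|\le\sigma^2$, obeys $\sup_t\|Y_t\|\prec\sigma$ w.h.p.
- A centered Gaussian matrix with $\|\mathbb EYY^*\|+\|\mathbb EY^*Y\|\lesssim1$ has $\mathbb E\|Y\|^2\prec1$.

*Proof.* Put $\mathcal G_t=\Lambda_0^{-1}+(e^t-1)\mu_0^{-1}$. Stop when one of the following bounds is saturated:
$$|G_{xy}(t)-G_{xy}(0)|\le\kappa,\quad1-Q\ge b-\kappa,\quad I\le\epsilon^{1/2},\quad-\kappa\mathcal G_t\le\Lambda^{-1}-\mathcal G_t\le\kappa\mathcal G_t.$$
Until then, $\eta\asymp\mu\asymp s$ on $X$, and $\iota\equiv I+\|u\|_\infty^2\lesssim\epsilon^{1/2}$. We improve all four bounds.

*Step 1: feedback.* The Jacobian $\partial\ln g_x/\partial\ln\eta_y$ is $\tilde Q_{xy}=K^-_{xy}\eta_y/g_x$. Its absolute row sums are at most one. A diagonal matrix of bounded condition number conjugates it to the symmetric matrix $e^{u/2}Qe^{u/2}$. Thus $\|(1-\tilde Q)^{-1}\|\lesssim1$, and the implicit function theorem defines the flow. Moreover,
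$$\big\|[(1+\tilde Q)/2]^l\big\|_{\infty\to\infty}\le\min\big(1,C|X|^{1/2}e^{-cl}\big), \tag{7}$$
so $\|(1-\tilde Q)^{-1}\|_{\infty\to\infty}\prec1$.

Represent the martingale increments per unit time by Gaussian vectors. Let $V$ be that of $vj$, with variance $s$ per site. That of $\ln\eta$ is
$$\zeta=(1-\tilde Q)^{-1}\partial_V\ln g .$$
The coefficients of $\partial_V\ln g_x$ are $O(K_{xz})$, and $\|K\|\lesssim1/s$ on $X$. Rows of $K$ and $\tilde Q$ have squared Euclidean norms $O(I/s)$ and $O(sI)$, respectively. Using $(1-\tilde Q)^{-1}=1+\tilde Q(1-\tilde Q)^{-1}$, we obtain
$$\operatorname{Cov}(V+\eta\zeta)\lesssim s,\qquad\operatorname{Var}\zeta_x\lesssim I,\qquad\mathbb E\|\zeta\|_\infty^2\prec I. \tag{8}$$

Write the drift of $\ln\eta$ as $-1+\dot\zeta$. The generator is
$$-\partial_{1_X}+\partial_{\dot\zeta}+\tfrac12\mathbb E(\partial_V+\partial_\zeta)^2 .$$
By (2), its leading terms nearly cancel on $G$:
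$$\big(-\partial_{1_X}+\tfrac12\mathbb E\partial_V^2\big)G=G(\eta-sg)1_XG=\partial_wG,\qquad w=(e^{-u}-1)1_X.$$

Let $\Phi=S(V/\eta)S$. By (1), $\mathbb E\Phi\Phi^*$ and $\mathbb E\Phi^*\Phi$ are bounded, so $\mathbb E\|\Phi\|^2\prec1$. The row norms of $GVG$ on $X$ also have bounded second moments. Now
$$\partial_V\partial_\zeta G=GVG\eta\zeta G+G\eta\zeta GVG .$$
By (8) and Cauchy–Schwarz, all second-order terms containing $\zeta$ have entries and row norms $\prec I^{1/2}$.

Computing the drift of $\ln g$ therefore gives $\|(1-\tilde Q)\dot\zeta\|_\infty\prec\iota^{1/2}$. Hence $\|\dot\zeta\|_\infty\prec\iota^{1/2}$, and the drift $\dot G$ of $G$ has entries and row norms $\prec\iota^{1/2}$ on $X$.

*Step 2: entries and fourth moments.* By (8), the bracket of $G_{xy}$ grows at rate $\lesssim(KsK)_{xy}\le I$, with products taken on $X$. Thus w.h.p.
$$|G_{xy}(t)-G_{xy}(0)|^2\prec\int_0^t\big[(KsK)_{xy}+|\dot G_{xy}|^2\big]dt'\prec\epsilon^{1/2}. \tag{9}$$
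This improves the first bound. Squaring and summing over $y$ gives
$$I_t\prec e^{-t}I_0+\int_0^te^{t'-t}\Big[\iota^2+\max_xs^{-1}\|sKp_x\|_2^2\Big]dt'.$$

Let $P=\mu^{-1/2}c\mu^{-1/2}$ on $X$. The stopping bounds imply, in operator norm,
$$sK=\bar P_t+O(\kappa),\qquad\bar P_t=\frac{P_0}{1+(e^t-1)(1-P_0)} .$$
Since $\|P_0\|\le1$, we have $\bar P_t^2\le2e^{-t}P_0^2(1-P_0)^{-1}$. Define
$$\Xi(p)=s_0^{-1}\langle p,P_0^2(1-P_0)^{-1}p\rangle.$$
It follows that
$$I_t\prec e^{-t}I_0+\int_0^te^{t'-t}\Big[\kappa^2I+\|u\|_\infty^4+\max_x\Xi(p_x)\Big]dt'. \tag{10}$$

The entries of $(1-P_0)^{-1}$ are nonnegative, so (5) gives $\Xi(e_y)\lesssim\epsilon$. Since $\Xi^{1/2}$ is a seminorm and $\|p_x\|_1\lesssim1$, we get $\Xi(p_x(t))\lesssim\epsilon$ at all times. Also $I_0\lesssim\epsilon$, because $\Lambda_0\lesssim s_0$. Absorbing the $\kappa^2$ term in (10) yields $I_t\prec\epsilon$.

The second part of (5) gives $\Xi(p_x)\lesssim n^{C_0}\|p_x\|_{6/5}^2\lesssim n^{C_0}s^{1/3}$. Applying (10) to $\sup_te^{t/3}I_t$ proves the last bound in (6).

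Finally, the stopping bound on $\Lambda^{-1}$ and the identity $(1-P_0)^{-1}=1+P_0+P_0^2(1-P_0)^{-1}$ give
$$\langle p_x,\Lambda_t^{-1}p_x\rangle\lesssim I+\Xi(p_x)\lesssim\epsilon^{1/2}. \tag{11}$$

*Step 3: drift of $\Lambda$.* The leading drift of $c_{xy}$ is
$$-[1_X(x)+1_X(y)]c_{xy}+\sum_{z\in X}c_{xz}c_{zy}/\mu_z .$$
Pairing with $\frac12(f_x-f_y)^2$ gives $-\langle\Lambda f,\mu^{-1}\Lambda f\rangle$.

For the remaining terms put $F=[S,f]$. Diagonal matrices commute with $f$. Thus (1), (3) and $\partial_w\Phi=(\frac12-S)w\Phi+\Phi w(\frac12-S)$ imply, in Hilbert–Schmidt norm,
$$\|\partial_w^lF\|\lesssim\|w\|_\infty^l\|F\|\ \ (l=1,2),\qquad\mathbb E\|\partial_VF\|^2\lesssim\|F\|^2,$$
$$\|\partial_w\partial_VF\|\lesssim\|w\|_\infty\big(\|\partial_VF\|+\|\Phi\|_{\rm op}\|F\|\big).$$
Every term containing $u$, $\zeta$ or $\dot\zeta$ therefore contributes $\prec\epsilon^{1/4}\Lambda(f)$.

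*Step 4: noise of $\Lambda$.* Let $Y=(\partial_V+\partial_\zeta)\Lambda$. We claim
$$\mathbb E\,Y\Lambda^{-1}Y\prec\epsilon^{1/4}\Lambda. \tag{12}$$
The explicit factors of $\eta$ contribute $\delta c_{xy}=c_{xy}(\zeta_x+\zeta_y)$. This form lies between $\pm2\|\zeta\|_\infty\Lambda$, so it satisfies (12).

For the rest, (8) reduces the estimate to single-site variations $\delta G=-Ge_zqe_z^*G$ with $|q|=1$, summed with weight $s$. For $h^z=(\delta\Lambda)f$,
$$|h^z_x|\le2\eta_x|G_{xz}||A_{zx}|,\qquad A_{zx}=\sum_yG_{zy}\eta_y\overline{G_{xy}}(f_x-f_y).$$
Put $\Gamma_x=\sum_y\eta_yK_{xy}(f_x-f_y)^2$, so that $\sum_x\eta_x\Gamma_x\le2\Lambda(f)$. By (1), both $\max_z|A_{zx}|^2$ and $s\sum_z|A_{zx}|^2$ are $O(\Gamma_x)$. Cauchy–Schwarz gives
$$s\sum_zK_{xz}|A_{zx}|^2\lesssim I^{1/2}\Gamma_x. \tag{13}$$

Write $\Lambda^{-1}=\mu^{-1}+\Theta$, where $\Theta$ has nonnegative entries. By (13), the $\mu^{-1}$ part of $s\sum_z\langle h^z,\Lambda^{-1}h^z\rangle$ is $O(I^{1/2})\Lambda(f)$. Next,
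$$\sum_{x'}\Theta_{xx'}\eta_{x'}K_{x'z}\lesssim s^{-1}[P^2(1-P)^{-1}]_{xz}\lesssim\epsilon^{1/2},$$
because the last matrix is positive semidefinite and (11) bounds its diagonal. The inequality
$$|h^z_xh^z_{x'}|\le2\eta_x\eta_{x'}\big(K_{x'z}|A_{zx}|^2+K_{xz}|A_{zx'}|^2\big)$$
then bounds the $\Theta$ part by $O(\epsilon^{1/2})\Lambda(f)$. This proves (12).

Itô's formula now gives
$$d\Lambda^{-1}=\mu^{-1}dt+O_\prec(\epsilon^{1/4})\Lambda^{-1}dt+\text{martingale},$$
with the error understood as a quadratic form. By (9), $\mu_t^{-1}=e^t\mu_0^{-1}(1+O_\prec(\epsilon^{1/4}))$.

For each integer $t_1$, conjugate by $\mathcal G_{t_1}^{-1/2}$. Since $\mathcal G_t$ increases, (12) bounds the martingale up to $t_1$ by $O_\prec(\epsilon^{1/8})$. As $\mathcal G_{t+1}\lesssim\mathcal G_t$, this improves the fourth stopping bound.

*Step 5: stability.* Apply Itô's formula to $Q_{xy}=-s\operatorname{Re}G_{xy}G_{yx}$. By (2), the leading drift is $-Q+Q^2$. By Step 1, the remainder has absolute row sums $\prec\epsilon^{1/4}$.

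A single-site variation gives $|(\delta Qf)_x|\lesssim|G_{xz}||A_{zx}|$, now with $A=sGfG$. Estimate (13) holds with $\Gamma_x=s\sum_yK_{xy}f_y^2$, and $\sum_{x\in X}\Gamma_x\lesssim\|f\|_2^2$. Hence the bracket rate of $Q$ is $O(\epsilon^{1/4})$.

The leading drift of $\mathcal R=(1-Q)^{-1}$ is $1-\mathcal R$. Therefore
$$\mathcal R_t=1+e^{-t}(\mathcal R_0-1)+O_\prec(\epsilon^{1/8}),$$
which improves the remaining bound. ∎

## IV. RARE REGIONS

Proposition 4 covers polynomial volumes, but on the infinite lattice it must fail somewhere. We now show how to combine local estimates and repair isolated failures.

### A. Gluing local estimates

Let $L$ be the power of two nearest $n^{10}$. *Cells* are the cubes $\mathcal C$ of the $L$-grid, and $l\mathcal C$ is the concentric cube of $l^3$ cells. A medium is *half-live* if at least half the sites of every cube of side at least $\sqrt n$ are live.

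**Lemma 5.** Consider a half-live medium of scale $n$. Let $X$ consist of the live sites of polynomially many cells $\mathcal C$. Assume regularity on the live sites of each $9\mathcal C$. Then the initial hypotheses of Proposition 4 hold, with $b=b_0-\vartheta-1/n$ and an absolute $C_0$.

Moreover, each $f$ on $X$ has a finitely supported extension with
$$\|\nabla f\|_2^2\le n^{C_0-1}\Lambda(f). \tag{14}$$

*Proof.* The bounds on $G,u,I$ follow from (4) and Lemma 1. For $Q$, use a partition $\sum\chi_{\mathcal C}^2=1$ with $\chi_{\mathcal C}$ supported in $3\mathcal C$. The localization error is $O((n^4/L)^2)$.

For $A\subset X$, let $\operatorname{cap}A=\sum_{x\in A,y\notin A}c_{xy}$, and let $\operatorname{cap}_{\mathcal C}A$ be its part within $7\mathcal C$. Let $m_l$ be the smaller of the numbers of live sites of $l\mathcal C$ inside and outside $A$. Put
$$h(m)=\min(sm,\sqrt s\,m^{2/3}),\qquad h_{\mathcal C}=h(m_3),\qquad\gamma=n^{-a/10}.$$
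The function $h$ is subadditive. We claim
$$\gamma h_{\mathcal C}\lesssim\operatorname{cap}_{\mathcal C}A+n^{-2}\sum_{\mathcal C'\subset5\mathcal C}h_{\mathcal C'}. \tag{15}$$

If $h_{\mathcal C}>0$, regularity holds on the live sites of $7\mathcal C$. Let $A'$ be whichever of $A$ and its live complement is smaller in $5\mathcal C$. Take $\chi=1$ on $3\mathcal C$, supported in $5\mathcal C$, with slope $O(1/L)$. Lemma 1 gives
$$\Lambda(\chi1_{A'})\lesssim\operatorname{cap}_{\mathcal C}A+s(n^4/L)^2m_5\lesssim\operatorname{cap}_{\mathcal C}A+n^{-2}h(m_5).$$
Here $h(m_5)\lesssim\sum_{\mathcal C'\subset5\mathcal C}h_{\mathcal C'}$. Indeed, either all these cells have the same majority and subadditivity applies, or two neighbors have opposite majorities and one has $m_3\ge L^3/4$.

For a lower bound, let $\varphi$ have cost $e$ in $\mathcal D(\chi1_{A'})$. Put $w=\operatorname{dist}(\varphi,\{0,1\})$. The Poincaré inequality on half-live cubes of side about $\sqrt n$ gives $s\sum_{3\mathcal C}w^2\lesssim e$.

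Let $\tilde\varphi$ be $\varphi$ truncated to $[1/3,2/3]$. On an edge $xy$ where $\nabla\tilde\varphi\ne0$, we have $w_x+|\nabla\varphi|\ge1/3$. Hence $\sqrt s|\nabla\tilde\varphi|\lesssim sw_x^2+|\nabla\varphi|^2$.

Some level set of $\varphi$ therefore has $O(e/\sqrt s)$ boundary edges within $3\mathcal C$, and differs there from $A'$ on $O(e/s)$ live sites. The isoperimetric inequality in a cube gives $h(m_3)\lesssim e$. With (4), this proves (15).

Summing (15) and absorbing the last term yields
$$\operatorname{cap}A\gtrsim\gamma\sum_{\mathcal C}h_{\mathcal C}\gtrsim\gamma h(|A|). \tag{16}$$
For the second inequality, note that if $A$ is the majority in $J$ cells, their union has at least $J^{2/3}$ boundary faces. Subadditivity handles the other cells.

Next integrate (15) over the level sets $\{f>t\}$ for $t>0$ and $\{f<t\}$ for $t<0$. Take the $\ell^2$ norm over cells and absorb again. Since $\int h_{\mathcal C}\,dt$ is at least $s$ times the oscillation of $f$ on the live sites of $3\mathcal C$,
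$$\gamma^2s^2\sum_{\mathcal C}(\operatorname{osc}_{3\mathcal C}f)^2\lesssim L^3\Lambda(f).$$
Giving each spent site the value at a live site of its cell proves (14). The Sobolev inequality $\|f\|_6\lesssim\|\nabla f\|_2$ then gives the second part of (5).

For the first part, take $f\ge0$ and let $t\ge0$ be its $\lceil s^{-3/2}\rceil$-th largest value. Put $f_1=(f-t)_+$ and $f_2=\min(f,t)$. Apply (16) to the level sets of $f_1^2$ and $f_2^4$, which lie in the linear and the $2/3$ regime of $h$, respectively. Cauchy–Schwarz gives
$$s\|f_1\|_2^2+\|f_2\|_6^2\lesssim\gamma^{-2}\Lambda(f).$$
By duality, $\langle p_x,\Lambda^{-1}p_x\rangle\lesssim\gamma^{-2}(I+s^{1/3})\ll\epsilon$. ∎

### B. Repairing a defect

Set $N=n^B$ and $\theta=N^{-1/120}$, where $B$ is a large fixed integer. Write $x\preceq y$ when $x\le n^Cy$ with $C$ **independent of $B$**. For large $B$, such factors are smaller than any fixed small power of $N$. For the rest of this section, $s=1/N$.

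Start from Lemma 5. Let $H$ be a set of at most $n^{32}$ live sites outside $X$, with $\eta\asymp1/n$. No regularity is assumed on $H$. Every site of $X\cup H$ has an independent unrevealed Gaussian increment of variance $1/n$. To *spend* a site means to reveal all its remaining potential and set $\eta=0$.

**Lemma 6.** Run the flow on $X$ until $s_T=1/N$. There is then a procedure that spends at most $N^{1.1}$ sites of $X\cup H$, all within distance $N^5$ of $H$, with the following outcome w.h.p.

All of $H$ is spent. Let $X'$ be the remaining sites of $X$ at distance at least $N^5$ from live sites outside $X\cup H$. On $X'$,
$$|G_{xy}-G_{xy}(0)|\le2\kappa,\quad1-Q\ge b-2\kappa,\quad\|u\|_\infty,I\preceq\theta,\quad\mathcal D_{X'}\preceq\Lambda. \tag{17}$$

*Proof.* At time $T$ we have $I\preceq\theta^{40}$ and $\|u\|_\infty\le n/N$. By (6) and (14),
$$\Lambda_T(f)\gtrsim\inf_{\varphi\in\mathbb R^X}\big[\Lambda_0(\varphi)+s\|f-\varphi\|_2^2\big]\ge n^{-C_0}\mathcal D_X(f). \tag{18}$$
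This settles the case $H=\emptyset$. Otherwise, removing the damping on $H$ might create a resonance. We first spend the sites where such a resonance could concentrate. Spent sites are deleted from $X$, and we abort if any asserted bound fails.

*Step 1: one round.* Take $Z\subset X$ with $s|Z|\preceq\theta^{-4}$. During $0\le t\le1$, reveal its remaining potential at rate $s$, and decrease its damping $\eta^0$ linearly to zero. For $\psi=G\sigma$ with a fixed source $\sigma$, (2) gives
$$d\psi=-G(dv\,j)\psi+G1_Z(\eta^0-sg)\psi\,dt .$$
In this step and the next, norms carry weight $s$ and are taken on $X$, except that $\|\cdot\|_Z$ is the $2$-norm on $Z$.

Stop if entries of $G$ on $X$ have moved by $\theta^8$ since time $T$, if $I$ reaches twice its bound at time $T$, or if $\|\psi\|_Z$ doubles. Until then $|\eta^0-sg|\lesssim s\theta^8$, and w.h.p.
$$|\delta\psi_y|^2\preceq\int s\sum_{z\in Z}K_{yz}|\psi_z|^2dt .$$
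Also $s\sum_{y\in X}K_{yz}\lesssim1$, by (1) off $Z$ and Hölder's inequality on $Z$. Minkowski's and Hölder's inequalities give
$$\|\delta\psi\|_\infty+\|\delta\psi\|_2\preceq\|\psi\|_Z,\quad\|\delta\psi\|_4\preceq\theta^{10}\|\psi\|_Z,\quad\|\delta\psi\|_Z\preceq\theta^9\|\psi\|_Z. \tag{19}$$
For columns, $\|Ge_x\|_Z\preceq\theta^9$. Thus w.h.p. no stop occurs during $n^C$ rounds.

Consider $F=\sum_{x\in X}\eta_x|\psi_x|^2$. Its drift contains the loss $-\sum_Z\eta^0_z|\psi_z|^2$ and, by (1), an Itô gain of at most $\sum_Zsg_z|\psi_z|^2$. The drift of $\psi$ adds $O(\theta^8(s|Z|)^{1/2}F^{1/2}\|\psi\|_Z)$. Hence the stopped process satisfies
$$\mathbb EF_{\rm end}\le(1+\theta^5)F_{\rm start}. \tag{20}$$

*Step 2: spreading all waves emitted by $H$.* Sources on $H$ form a real space of dimension $r=4|H|$. On this space define
$$U(\sigma)=e^{-n}|\sigma|^2+\sum_{x\in X}\eta_x|(G\sigma)_x|^2,\qquad e^{-n}\le U\lesssim n .$$
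For a $U$-orthonormal basis $\sigma_i$, put $\lambda_x=\sum_i|(G\sigma_i)_x|^2$. Then $\sum_x\eta_x\lambda_x\le r$.

Perform a round on $Z=\{\lambda>\theta^4\}$. This set is small enough for Step 1, and Lemma 1 places it within distance $N^5$ of $H$. Call the round successful if the new form satisfies $U'\ge U/10$. Otherwise recompute $\lambda$ and repeat.

Let $x_i$ be the eigenvalues of $U'$ relative to $U$, and $\bar x$ their mean. On failure one is below $1/10$. Multiplying that one by $e$ and using the arithmetic–geometric mean inequality gives
$$\Big(e\prod_ix_i\Big)^{1/r}\le\bar x+\frac1{5r}.$$
By (20), the right side has conditional expectation at most $e^{1/(2r)}$. The determinants telescope, so $J$ consecutive failures have probability $O(ne^ne^{-J/(2r)})$. Success therefore occurs w.h.p. within $4rn$ rounds.

After any such round, (19) gives $\|G\sigma_i\|_4^4\preceq\theta^4$ on the remaining sites. After success this also holds for the new orthonormal basis, so $s\sum\lambda_x^2\preceq\theta^4$.

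Perform one last round, on $Z=\{\lambda>\theta^2\}$. Here $s\sum_Z\lambda_x\preceq\theta^2$. By (19), $U$ changes by a factor $1+o(1)$, and afterwards
$$|(G\sigma)_x|^2\preceq\theta^2U(\sigma)\qquad\text{for all }\sigma\text{ and all }x\in X. \tag{21}$$
The number of sites spent is $\preceq N\theta^{-4}\ll N^{1.1}$.

*Step 3: spending $H$.* The resulting change is $\delta G=-G\mathcal TG$, where $\mathcal T=\delta M-\delta M\,G_{\rm new}\delta M$ is supported on $H$. Lemma 2 gives $\|\mathcal T\|\le e^{n/4}$ w.h.p.

Let $\varphi$ be supported in $X$ with $\sum|\varphi_x|^2/\eta_x\le1$. Then $\delta G\varphi=G\sigma$ with $U(\sigma)\le5$, because $\|\delta S\|\le2$ and $e^{-n}|\sigma|^2$ is negligible. By (21), $\delta G$ restricted to $X$ has row norms $\preceq\theta$, and symmetry gives the same for columns. Applying (21) again to each column gives $|\delta G_{xy}|\preceq\theta^2$. Also $\|\delta S\|_{\rm HS}^2\lesssim r$, by its rank.

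Together with (19), this proves the bounds on $G,Q,u,I$ in (17).

*Step 4: the Dirichlet form.* Let $\delta G$ now be the total change since time $T$. For remaining sites $x$, put
$$w_x=s\sum_{y\in X}|\delta G_{xy}|^2+\sum_{y\text{ newly spent}}\eta_y(T)K_{xy}(T).$$
Then $w_x\preceq\theta^2$; for $y\in H$ this uses $\lambda_x\le\theta^4$ in the first round. Also $s\sum_xw_x\preceq\theta^{-4}$, by (1), (19) and the rank bound. Hence $\|sw\|_{3/2}\preceq\theta^2$ in the unweighted norm.

For $f$ on $X'$, Lemma 1 gives, up to a negligible multiple of $\|f\|_2^2$,
$$\Lambda_T(f)\le2\Lambda(f)+Cs\sum_xw_xf_x^2 .$$
Write $f=(f-\varphi)+\varphi$ and use Hölder's and Sobolev's inequalities. The last sum is then $\preceq\theta^2\mathcal D_{X'}(f)$, which is absorbed by (18). ∎

### C. Matching different flows

**Lemma 7.** Let $\mathcal C$ be a cell at scale $N$. Suppose two media of scale $N$ have the same potential and live sites in $5\mathcal C$. Suppose that both satisfy (17) there, and that $w=\ln(\eta'/\eta)=O(\kappa)$ there. Then $|w|\preceq\theta$ on $\mathcal C$.

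*Proof.* We have $w=\ln(g'/g)+u'-u$. For $x\in3\mathcal C$, Lemma 1 and Taylor expansion with (3) give
$$w_x=\tfrac12[(1+\tilde Q)w]_x+O\Big(\kappa\max_{|y-x|\le N^4}|w_y|\Big)+O(n^C\theta).$$
Iterate $l=O(\ln N)$ times and use (7). Since $l\kappa\ll1$, the maximum of $|w|$ on a cube is at most half its maximum on the $(l+1)N^4$-neighborhood, plus $n^{C+1}\theta$. Repeating this $O(\ln N)$ times stays within $3\mathcal C$ and proves the claim. ∎

## V. THE DELOCALIZED PHASE

### A. Induction on scales

Fix $B$ large enough for Sec. IV, and then take $W$ small. Set $n_k=W^{-2B^k}$, with cell sizes $L_k$. Realize $v_x$ as a complex Brownian motion at time $W^2$.

At level $k$ we construct a configuration on $\mathbb Z^3$. Spent sites carry their final potential. Live sites carry the Brownian value at time $W^2-1/n_k$, have damping $\asymp1/n_k$, and have their later increments uninspected. Cells are labeled good or bad, as in multiscale analysis [11]. We require:

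1. The configuration satisfies the scale-$n_k$ and half-live conditions.
2. If $\mathcal C$ is good, every medium of scale $n_k$ that copies the configuration on $11\mathcal C$ is regular on the live sites of $9\mathcal C$, with tolerance $\vartheta_k$.
3. A cell is bad with probability at most $n_{k+1}^{-40}$. All data depend only on Brownian paths within distance $C_BL_k$.

Here $\vartheta_0=1/n_0$ and $\vartheta_{k+1}=\vartheta_k+3n_k^{-a/40}$, so the tolerances stay small. At level zero, Lemmas 1 and 3 make every cell good.

Write $n=n_k$, $N=n_{k+1}$ and $L'=L_{k+1}$. Link bad cells at distance at most $100L'$. Call a component *small* if it has at most $n$ cells and diameter at most $10^4BL'$. There are two kinds of task.

- A small component has a task whose region consists of the new cells within $40L'$ of it. New cells within $20L'$ of it are assigned to this task.
- A new cell $\mathcal C$ farther than $20L'$ from all bad cells has its own task, with region $17\mathcal C$.

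Each task starts from the medium that copies the configuration within $10L_k$ of its region and has $(\eta,v)=(\bar g/n,0)$ elsewhere. Let $X$ and $H$ be the live sites of the good and bad old cells in the region. Apply Lemmas 5 and 6.

A site becomes spent exactly when its last increment has been inspected, even if the task fails. All other live sites advance to time $W^2-1/N$. They take their damping from the assigned task if it succeeds, and otherwise receive $\bar g/N$. A new cell $\mathcal C$ is good if all cells of $11\mathcal C$ are assigned to successful tasks.

*Property 1.* Each new batch of spent sites has at most $N^{1.1}$ elements, and distinct batches are more than $90L'$ apart. Clusters therefore have $O(N^{1.1}n^2)\le N^2$ sites. In a cube of side at least $\sqrt N$, the spent fraction is $O(\sum_ln_l^{1.1-1.5})<1/2$.

*Property 2.* The final medium of a successful task has the new potential and live set on $17\mathcal C$, for each assigned cell $\mathcal C$. It satisfies (17) on $15\mathcal C$. Its damping there is $n/N$ times the old one, up to a factor $1+O(\kappa)$.

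If $\mathcal C$ is good, Lemma 7 shows that this damping agrees with the new configuration on $11\mathcal C$ to relative accuracy $\preceq\theta$. By (3), replacing it preserves (17), with an additional error $\preceq\theta$. For large $B$, this implies (4) at scale $N$ with room to spare. Lemma 1 then allows any exterior of scale $N$.

*Property 3.* The construction has the stated range. A bad new cell requires either a failed task or a nearby component that is not small. Given the past, a task fails with probability below every fixed power of $1/n$.

A nearby component that is not small contains $5B$ bad cells within distance $C_BL'$, spaced widely enough to be independent. The probability of this is at most
$$\big[(C_BL')^3N^{-40}\big]^{5B}\ll N^{-40B}=n_{k+2}^{-40}.$$
This closes the induction. The origin is ever spent with probability $O(\sum_kn_{k+1}^{15-40})$.

### B. Proof of Theorem 1

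Fix $k$, and put $N=n_{k+1}$ and $\ell=L_{k+1}$. Let $\Omega$ be the union of the level-$k$ cells meeting $\Box_{2\ell}$. With probability at least $0.95$, all these cells are good and the origin is live.

Start a task on $\Omega$, but run its flow to $s_T=N^{-100}$. Then spend all of $X$. This last change of $M$ is w.h.p. at most $N^{-49}$, while $\|G|_{X\times X}\|\lesssim N^{30}$. Hence $g_0\ge\bar g/2$ afterwards.

The resulting medium has the true potential and no damping on $\Omega$, the level-$k$ configuration on a collar, and constant data outside. This description defines it on the whole probability space. Its exterior is independent of the potential in $\Box_\ell$, so Lemma 2 applies there.

Put $\psi_x=\bar\alpha_{x0}$. The $j$-component of $MGe_0=e_0$ reads $(\mathcal H-E)\psi=0$ on $\Omega$. Moreover,
$$\mathbb P(\psi_0\ge\bar g/2)\ge0.9,\qquad\mathbb P(|\psi_x|>t)\le\frac C{(Wt)^2}\quad(x\in\Box_\ell). \tag{22}$$

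For (ii), choose $\ell>L+1$. Then
$$|\psi_0|\le3\sum_{|y|=L}|R_{\Box_L}(0,y)|\max_{|z|=L+1}|\psi_z|.$$
By (22), the maximum is at most $CL/W$ with probability $0.9$. This proves (ii).

For (i), use $\sum_x(1+|x|)^{-4}<\infty$. With probability at least $1/2$, the equation has a solution in the interior of $\Box_\ell$ with $\psi_0=1$ and $|\psi_x|\le CW^{-1}(1+|x|)^2$. These events decrease with $\ell$, and compactness gives a solution on $\mathbb Z^3$ on their intersection. Existence of a nonzero solution with this order of growth is translation invariant, so by ergodicity it has probability one.

Finally, suppose $\psi,\psi'\in\ell^2$ solve the equation for potentials differing only at $x$. Symmetry gives $(v_x-v'_x)\psi_x\psi'_x=0$. Thus at most one value of $v_x$ admits an $\ell^2$ solution with $\psi_x\ne0$, and almost surely there is no nonzero $\ell^2$ solution. ∎

## VI. CRITICAL BEHAVIOR

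Corollary 2 follows by combining Theorem 1 with the standard arguments of [12,13].

Expand $R_\Omega(x,y)$ over self-avoiding paths, as products of diagonal resolvents in successively depleted domains. Integrating the potentials in path order bounds each factor by $\sup_z\mathbb E|v-z|^{-1}=\sqrt\pi/W$. There are at most $6\cdot5^{l-1}$ paths of length $l$, so $\xi<\infty$ for $W>5\sqrt\pi$.

When $\xi<\infty$, the boundary representation used in Sec. V B and the Borel–Cantelli lemma exclude nonzero polynomially bounded solutions. For $W\le W_0$, Theorem 1(ii) gives $\tau_L\gtrsim WL^{-3}$, so $\xi=\infty$.

Let $\tau^*(r)$ be the supremum of $\mathbb E|R_\Omega(x,y)|$ over finite $\Omega$ and $|x-y|\ge r$. Apply the resolvent identity at the boundaries of $x+\Box_L$ and $x+\Box_{L+1}$. Lemma 2 bounds the conditional mean of the middle factor, and the two outer factors are independent. Hence
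$$\tau^*(r+L+2)\le CW^{-1}L^4\tau_L\,\tau^*(r).$$
Thus $\xi<\infty$ exactly when $CL^4\tau_L<W$ for some $L$. This is an open condition, and at a boundary point $\tau_L(W_c)\ge cL^{-4}$ for every $L$.

If $L^{3/2}|W-W_c|$ is small, the likelihood ratio of the two Gaussian laws on $\Box_L$ has bounded fifth moment. Hölder's inequality, and interpolation with the $3/2$ moment from Lemma 2, give $\tau_L(W_c)\le C\tau_L(W)^{2/5}$. Therefore $\tau_L(W)\ge cL^{-10}$ at $L\asymp|W-W_c|^{-2/3}$. This forces $\xi(W)\ge cL/\ln L$. ∎

## VII. SUMMARY

We have proved that the three-dimensional Anderson model with circular Gaussian disorder has a delocalized phase at fixed disorder strength. It therefore has an Anderson transition in class AI$^\dagger$, with a diverging localization length. If the divergence follows a power law, then $\nu\ge2/3$, consistent with the estimate of [2].

The proof does not determine $\nu$ or show that the critical disorder is unique. Our length is defined by Green functions in cubes rather than by Lyapunov exponents of bars. Box disorder and the class A models of [2] are not covered. In class A, complex symmetry is absent, so two damping fields would have to be controlled.

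## APPENDIX: THE FREE MEDIUM

We prove Lemma 3. Let $\omega(k)=2\sum_i\cos k_i-E_1$, and normalize $\int dk=1$. Define $\eta_*$ by
$$s\int\frac{dk}{\omega^2+\eta_*^2}=1 .$$
Then $\eta_*=(1+o(1))\pi\rho_0(E_1)s$, so $\eta=(\eta_*^2-E_2^2)^{1/2}\asymp s$. The symbol of $G^0$ is
$$\frac{\eta-(\omega-iE_2)j}{\omega^2+\eta_*^2}.$$
Hence $\bar g=\eta/s$ and $u=0$. Also $K_{xy}=|r_{x-y}|^2$, where $\hat r=(\omega-i\eta_*)^{-1}$.

The time representation of the resolvent gives $|r_x|\le\int_0^\infty\prod_i|J_{x_i}(2t)|\,dt$. The Bessel bound $|J_l(t)|\le\min(1,C|t^2-l^2|^{-1/4})$ [14] and Hölder's inequality give $|r_x|\lesssim(1+|x|)^{-1/6}$. Splitting the sum at $|x|=s^{-3/10}$ and using $s\sum_xK_{0x}=1$ yields $I\lesssim s^{1/10}$.

Put $\omega_q(k)=\omega(k+q)-\omega(k)$ for $q\in[-\pi,\pi]^3$. The symbol of $1-sK$ is
$$\frac s2\int|\hat r(k+q)-\hat r(k)|^2dk\gtrsim\frac1s\int_{|\omega|\le s}\min(1,\omega_q^2/s^2)\,dk. \tag{23}$$
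Consider the eight points with $\cos k_i=E_1/6$. Near each, the shell $|\omega|\le s$ has volume $\asymp s$.

For $|q|$ below a small constant, a suitable choice of signs of the $k_i$ gives $|\omega_q|\gtrsim|q|$ on a fixed neighborhood. For larger $|q|$, use
$$\partial_i\omega_q=-4\cos(k_i+q_i/2)\sin(q_i/2).$$
For some $i$ and one sign of $k_i$, this is bounded away from zero. Near that point, $\{|\omega_q|<cs\}$ has volume $O(cs)$ and occupies at most half the shell when $c$ is small.

In both cases, (23) is $\gtrsim\min(1,|q|^2/s^2)$. The symbol of $\Lambda$ is therefore $\gtrsim\min(s,|q|^2)$, which proves $\Lambda\gtrsim\mathcal D_X$.

Finally, $1-Q=(1-sK)+2s|\alpha|^2$, with the square taken entrywise. The last term has symbol $2s\int\hat\alpha(k)\hat\alpha(k+q)\,dk$. This is nonnegative, and it is $\gtrsim1$ for $|q|\le s$. Together with (23), it gives $1-Q\ge b_0$. ∎
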